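\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\sat}{\mathrm{sat}}

\begin{document}

\title{Veronese Varieties on General Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $r\geq1$. We show that if $n\geq d^r+C(r)\,d^{r-1/(r+2)}$, then on a \emph{general} complex hypersurface of degree $d$ in $\PP^n$, and for every $e$, the copies of $\PP^r$ embedded by forms of degree $e$ are parametrized by an integral, locally factorial, local complete intersection scheme of the expected dimension. The case $r=1$ is that of smooth rational curves. The leading term $d^r$ is optimal, and no result for all smooth hypersurfaces can have a leading term smaller than $2d^r$.

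The proof has three ingredients:
\begin{enumerate}
\item An estimate, for bounded $e$, of the number of conditions that a map imposes on hypersurfaces.
\item A toric specialization, which extends the estimate to all $e$ with a small relative error.
\item A localization of the obstructions to deforming a map, which removes the error.
\end{enumerate}
\end{abstract}

\maketitle

\section{Summary}

\subsection{Brief Summary}

We work over $\CC$. Let $X\subset\PP^n$ be a hypersurface of degree $d\geq2$. For $r,e\geq1$, let $R^r_e(X)$ be the open subscheme of the Hilbert scheme consisting of the subvarieties $Y\subset X$ with $(Y,\OO_Y(1))\cong(\PP^r,\OO(e))$. We call these \emph{Veronese varieties}; they need not be linearly normal.

The scheme $R^1_e(X)$ parametrizes smooth rational curves. Harris, Roth and Starr \cite{HRS} proved that it is an integral local complete intersection of the expected dimension, for all $e$, when $X$ is general and $n+1>2d$. We extend this to every $r$, with the factor $2$ replaced by a factor that tends to $1$.

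\begin{thm}\label{main}
For every $r\geq1$ there is a constant $C=C(r)$ with the following property. Let $d\geq2$ and
\[
n\geq d^r+C\,d^{\,r-\frac1{r+2}},
\]
and let $X\subset\PP^n$ be a general hypersurface of degree $d$. Then for every $e\geq1$ the scheme $R^r_e(X)$ is an integral, locally factorial, local complete intersection scheme of dimension
\begin{equation}\label{expdim}
(n+1)\binom{e+r}{r}-\binom{de+r}{r}-(r+1)^2 .
\end{equation}
\end{thm}

A single Zariski open set of hypersurfaces serves for all $e$. The leading term cannot be lowered: if $n+1<d^r$, then \eqref{expdim} is negative for large $e$. Nor can ``general'' be replaced by ``smooth''. The Fermat hypersurface contains a linear space of dimension $\lfloor (n-1)/2\rfloor$. If $4r+4\leq n+1\leq2d^r-2$ and $e$ is large, the Veronese varieties in that linear space form a family of dimension greater than \eqref{expdim}.

We study the parametrized problem, and we allow base points. Let $F$ be the equation of $X$ and put $N=n+1$. Let $V$ and $B$ be the spaces of forms of degrees $e$ and $de$ on $\PP^r$, and let $A=V^N$. Define
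\[
\Phi:A\rightarrow B,\quad \Phi(f)=F(f),\qquad Q_e=\Phi^{-1}(0).
\]
Theorem~\ref{main} follows quickly from the next statement.

\begin{thm}\label{cone}
Under the hypotheses of Theorem~\ref{main}, the following hold for every $e\geq1$.
\begin{enumerate}
\item The points of $Q_e$ at which $d\Phi$ is not surjective form a set of codimension at least $\dim B+4$ in $A$.
\item Some point of $Q_e$ defines a closed embedding $\PP^r\rightarrow X$.
\end{enumerate}
\end{thm}

\subsection{Detailed Summary}

Write $U_f\subset V$ for the span of the entries of $f$. The condition $F(f)=0$ imposes $\dim U_f^d$ linear conditions on $F$. In Section~\ref{sec-low} we show that, for $e$ at most a fixed power of $d$, the locus where $U_f^d$ has codimension $w>0$ in $B$ has codimension greater than $w$ in $A$. This settles such $e$. It also shows that, for such $e$, maps with many obstructions have large codimension. This is the only step that uses the generality of $X$. It cannot work for all $e$, since $\dim U_f^d$ is bounded independently of $e$.

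For larger $e$ we specialize the multiplication of polynomials so that the equations contain many disjoint copies of a problem of bounded size. In Section~\ref{sec-dim} this gives a codimension estimate for every subsystem of the equations. The estimate has an error term, which is a small multiple of the number of equations \emph{in the subsystem}.

In Section~\ref{sec-loc} we remove the error. Given a family of obstructed maps, we find a subscheme of $\PP^r$ that carries the obstructions. Its Hilbert function is comparable to the number of obstructions, and it can be held fixed at a small cost in dimension. The equations away from this subscheme are unobstructed, so they can be discarded. For the remaining subsystem the error is smaller than the codimension gained from the obstructions.

For $r=1$ the range of \cite{HRS} was enlarged by Beheshti and Kumar \cite{BK}, and then to $d\leq n-2$ by Riedl and Yang \cite{RY}. Tseng \cite{Ts} treats curves of low degree when $d=n-1$. These proofs use stable maps and bend-and-break, which we do not. For $r=1$ the range of \cite{RY} is larger than ours.

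For $r\geq2$, the earlier results known to us require $n$ to grow with $e$. Starr \cite{St} treats linearly normal Veronese varieties on general hypersurfaces. For arbitrary smooth hypersurfaces, Browning and Yamagishi \cite{BY} (for $r=2$) and Mishra \cite{Mi} use the circle method. They prove that the space of morphisms from $\PP^r$ is irreducible of the expected dimension, in the range $n+1>2^d(d-1)\binom{de+r-1}{r-1}$ as stated in \cite{Mi}. Mishra also reports forthcoming work of Hase-Liu on arbitrary sources, based on \cite{HL}. By the Fermat example, a method that applies to all smooth hypersurfaces cannot reach the range of Theorem~\ref{main} when $d$ is large.

The exact analogue of \cite{RY} would be the range $n\geq d^r+C(r)$ for large $d$. We do not prove this, and we do not claim that our second term is optimal.

Several of our tools are borrowed. Varying $X$ in order to control maps of bounded degree goes back to \cite{HRS} and \cite{RY}. Lemma~\ref{gin} is a form of Galligo's theorem on generic initial ideals \cite[\S15.9]{E}. Lemma~\ref{gens} uses the standard description of tangent spaces to catalecticant loci \cite{IK}. The specialization is the one attached to a regular subdivision of a polytope \cite{GKZ}. The idea of discarding equations that lie in the square of the Jacobian ideal comes from Tougeron's implicit function theorem \cite{To}. We also use Skoda's division theorem in the algebraic form due to Ein and Lazarsfeld \cite{EL}.

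\subsection{Notation}

The integer $r$ is fixed, and constants implied by $O(\cdot)$ depend only on $r$. We choose an integer $L_0$ large in terms of $r$, and then $C$ large in terms of $r$ and $L_0$. Put
\begin{gather*}
\delta=\frac1{r+2},\qquad \iota=N-d^r\geq Cd^{r-\delta},\qquad n_0=2^{r+1},\\
L=\max(d,L_0),\qquad \gamma=L^{-r-1},\qquad \lambda=L^{1/2},\qquad e_1=L^{3r^2+7r+3}.
\end{gather*}
A degree $e$ is \emph{low} if $e\leq e_1^2$. A \emph{cone} is a subset of a vector space that is stable under nonzero scalars. A product of linear spaces of polynomials means the span of the products.

\section{Products of Linear Systems}

Let $P\subset\mathbb R^r$ be either the standard simplex $\Delta$ or the cube $\square=[0,1]^r$. Let $S_m$ be the span of the monomials $t^a$ with $a\in mP\cap\ZZ^r$. We write $S_m^\square$ when we need to specify the cube. The graded ring $S=\bigoplus S_m$ is the section ring of $\OO(1)$ on $\PP^r$, or of $\OO(1,\dots,1)$ on $(\PP^1)^r$. In both cases we set $V=S_e$ and $B=S_{de}$, and we define $A$, $\Phi$, $Q_e$ and $U_f$ as above.

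Fix a monomial order. For a subspace $K\subset S_m$, let $D(K)$ be the set of lattice points of $mP$ that are not leading exponents of elements of $K$. Thus $|D(K)|=\codim K$. A \emph{staircase} is a subset of $\NN^r$ that is closed under decreasing a coordinate. The next two lemmas are valid over any field of characteristic zero.

\begin{lem}\label{gin}
Given finitely many subspaces $K_i\subset S_{m_i}$, there is a graded automorphism of $S$ after which every $D(K_i)$ is a staircase.
\end{lem}

\begin{proof}
Let $\epsilon_1,\dots,\epsilon_r$ be the standard basis of $\ZZ^r$. Define commuting derivations $\xi_j$ of $S$ by letting $\xi_j$ send $t^a\in S_m$ to $(m-|a|)t^{a+\epsilon_j}$ for the simplex, and to $(m-a_j)t^{a+\epsilon_j}$ for the cube. Let $x_1,\dots,x_r$ be indeterminates. For $K\subset S_m$ put
\[
K_x=\exp\Big(\sum x_j\xi_j\Big)\big(K\otimes\CC(x)\big).
\]
This space is stable under $\xi_j-\partial/\partial x_j$. Apply that operator to an element with leading term $t^a$ and leading coefficient $1$. If $a+\epsilon_j\in mP$, the result has leading exponent $a+\epsilon_j$. Hence $D(K_x)$ is a staircase. Now give the $x_j$ general values.
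\end{proof}

\begin{lem}\label{prod}
Let $K_i\subset S_{m_i}$ be subspaces, let $p_i\geq1$, and put $m=\sum p_im_i$. Then
\[
\codim\prod_iK_i^{p_i}\leq\sum_i\lceil m/m_i\rceil^r\codim K_i .
\]
In particular $\codim K^p\leq p^r\codim K$.
\end{lem}

\begin{proof}
We may assume that the $D(K_i)$ are staircases. For a lattice point $y\in mP$ put $a_i=\lfloor m_iy/m\rfloor$, rounding each coordinate down. Then $a_i\in m_iP$ and $\sum p_ia_i\leq y$ coordinatewise.

Suppose that $a_i\notin D(K_i)$ for all $i$. Take $p_i$ copies of each $a_i$. We can increase their coordinates one unit at a time, keeping each copy in its polytope $m_iP$, until the sum is $y$. The increased points are still leading exponents, so $y$ is a leading exponent of the product. Finally, each value of $a_i$ arises from at most $\lceil m/m_i\rceil^r$ points $y$.
\end{proof}

\begin{lem}\label{gens}
Let $m,m'\geq1$ and $l\geq\lceil 1+m'/m\rceil^r+\lceil1+m/m'\rceil^r$. Let $\mc G\subset S_m^{\,l}$ be an irreducible closed subset of codimension $c$. For general $(g_1,\dots,g_l)\in\mc G$, the space $\sum g_iS_{m'}$ has codimension at most $c$ in $S_{m+m'}$.
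\end{lem}

\begin{proof}
Let $h$ be the general codimension. Over a dense open subset of $\mc G$, the pairs $(g,\alpha)$ with $\alpha\in S_{m+m'}^*$ vanishing on $\sum g_iS_{m'}$ form an irreducible variety of dimension $\dim\mc G+h$. Let $W$ be the closure of its image in $S_{m+m'}^*$.

For general $\alpha\in W$, let $\rho$ be the rank of the pairing $(u,u')\mapsto\alpha(uu')$ on $S_m\times S_{m'}$, and let $K$ and $K'$ be its two kernels. The fiber over $\alpha$ lies in $K^{\oplus l}$. Since the rank is constant near $\alpha$, every tangent vector to $W$ at $\alpha$ vanishes on $KK'$. Lemma~\ref{prod} gives $\dim W\leq l\rho$. Therefore
\[
\dim\mc G+h\leq l\rho+l(\dim S_m-\rho)=l\dim S_m.\qedhere
\]
\end{proof}

\section{Specializations}\label{sec-spec}

Fix integers $1\leq b<q$ with $e\geq2rb$. A \emph{block} is a cube $\sigma=qj+[0,b]^r$, with $j\in\NN^r$, that is contained in $eP$. A \emph{level} is a positive rational number $\mu$ such that $\mu b$ and $\mu q$ are integers. Put $S(\mu)=S_{\lfloor\mu e\rfloor}$.

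The cubes $\mu\sigma$ are disjoint lattice cubes in $\lfloor\mu e\rfloor P$. For $u\in S(\mu)$, define $u_\sigma\in S^\square_{\mu b}$ by keeping the terms of $u$ with exponent in $\mu\sigma$ and translating $\mu\sigma$ to the origin. The map $u\mapsto(u_\sigma)_\sigma$ is surjective onto the direct sum. For $D\subset\NN^r$, we regard $\CC^{D\cap\mu\sigma}$ as the quotient of $S^\square_{\mu b}$ that records the corresponding coefficients. We also put $S(0)=\CC$, with $u_\sigma=u$.

\begin{lem}\label{spec}
Let $Z\subset V^k$ be an irreducible closed cone. Suppose given finitely many data $(\mc G,\nu,K,\rho)$ as follows:
\begin{itemize}
\item $\mc G$ is a linear space of forms of some degree $m\geq1$ in $k$ variables;
\item $\nu$ is zero or a level, and $K$ is a subspace of $S(\mu)$, where $\mu=m+\nu$;
\item for all $f\in Z$, the image of $\mc G(f)S(\nu)$ in $S(\mu)/K$ has dimension at most $\rho$.
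\end{itemize}
Then there is an irreducible closed cone $Z_0\subset V^k$ with $\dim Z_0=\dim Z$, and for each datum a staircase $D\subset\mu eP$ with $|D|=\codim K$, such that for all $f\in Z_0$ the map
\[
\mc G\otimes S(\nu)\rightarrow\bigoplus_\sigma\CC^{D\cap\mu\sigma},\qquad G\otimes u\mapsto\big(G(f_\sigma)u_\sigma\big)_\sigma
\]
has rank at most $\rho$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{gin}. Then pass to the limit under a one-parameter group of rescalings of the $t_i$ whose weights induce the monomial order on the finitely many exponents involved. Each $K$ becomes the span of the monomials outside a staircase $D$. We replace $Z$ by a component of its flat limit, which is a cone of the same dimension. The group acts by ring automorphisms and the rank conditions are closed, so the hypotheses still hold.

Next choose a convex, piecewise linear function $\psi:\mathbb R\rightarrow\mathbb R$ whose slope changes exactly at the points $qj$ and $qj+b$, for $j\in\ZZ$. Put $\omega_\mu(a)=\mu\sum_i\psi(a_i/\mu)$. We may arrange that the finitely many values we need are integers. Rescale each monomial $t^a\in S(\mu)$ by $\tau^{-\omega_\mu(a)}$. This preserves monomial subspaces, and it transforms the multiplication into
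\[
t^a*t^{a'}=\tau^{\,\omega_\mu(a)+\omega_{\mu'}(a')-\omega_{\mu+\mu'}(a+a')}\,t^{a+a'}.
\]
The exponent of $\tau$ is nonnegative by convexity. If $a+a'\in(\mu+\mu')\sigma$, it is zero exactly when $a\in\mu\sigma$ and $a'\in\mu'\sigma$. So at $\tau=0$ we have $(u*u')_\sigma=u_\sigma u'_\sigma$.

Let $Z_0$ be a component of the flat limit of $Z$ as $\tau\rightarrow0$. The rank conditions hold on $Z_0$ for the limit product. Composing with the projection $\CC^D\rightarrow\bigoplus_\sigma\CC^{D\cap\mu\sigma}$ gives the lemma.
\end{proof}

Staircases can be very thin. It is important that the blocks nevertheless cover most of each one.

\begin{lem}\label{cover}
Let $D\subset\mu eP$ be a staircase and let $0\leq\theta<1$. For each block $\sigma$, consider the cube of side $(1-\theta)\mu b$ that has the same lowest corner as $\mu\sigma$. The number of points of $D$ lying in none of these cubes is
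\[
O\Big(\theta+\frac{q-b}{b}+\frac be\Big)|D|.
\]
\end{lem}

\begin{proof}
A line parallel to a coordinate axis meets $D$ in an initial segment of $\NN$. In such a segment, the proportion of integers whose residue modulo $\mu q$ exceeds $(1-\theta)\mu b$ is at most $\theta+(q-b)/b$. Sum over the $r$ directions.

Any other uncovered point $y\in D$ lies in a cube $\mu(qj+[0,b]^r)$ that is not contained in $\mu eP$. Then for some $i$ we have $y_i>\mu e/2r$ and $y+r\mu b\,\epsilon_i\notin\mu eP$. A line in direction $i$ contains at most $r\mu b$ such points. If it contains one, then it contains more than $\mu e/2r$ points of $D$. So there are $O(b/e)|D|$ such points.
\end{proof}

\section{Maps of Low Degree}\label{sec-low}

Throughout this section $e$ is low, and $P$ is either the simplex or the cube. We first bound the codimension of $U_f^d$, using a small batch of entries of $f$ at a time.

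\begin{lem}\label{batch}
Suppose that $d\geq L_0$ and $e\geq d^{2\delta}$. Let $k=\lceil d^{1-\delta}\rceil$ and $m\in\{d-1,d\}$. Let $Z\subset V^k$ be an irreducible closed cone of codimension $c$, and let $K\subset S_{me}$ be a subspace. For general $g\in Z$,
\[
\codim(K+U_g^m)\leq O(d^{-\delta})\codim K+\big(1+O(d^{-\delta})\big)\frac{d^rc}{k}.
\]
\end{lem}

\begin{proof}
Take $b=\lceil d^\delta\rceil$ and $q=b+1$. Put $v=(b+1)^r=\dim S_b^\square$, and note that $v=O(d^{-\delta}k)$. Apply Lemma~\ref{spec} with $\mc G$ the space of all forms of degree $m$ and with $\nu=0$. Let $g$ be the generic point of $Z_0$. We must bound from below the rank of
\begin{equation}\label{blockmap}
\mc G\rightarrow\bigoplus_\sigma\CC^{D\cap m\sigma},\qquad G\mapsto(G(g_\sigma))_\sigma ,
\end{equation}
with scalars extended to $\CC(Z_0)$.

Order the blocks. Let $E_\sigma$ be the field generated by the coefficients of the $g_{\sigma'}$ with $\sigma'<\sigma$. Write $kv-c_\sigma$ for the transcendence degree of $g_\sigma$ over $E_\sigma$. Then $\sum c_\sigma\leq c$. Let $U_\sigma\subset S^\square_b$ be the span of the entries of $g_\sigma$. The codimension formula for determinantal loci gives
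\begin{equation}\label{span}
\codim U_\sigma\leq c_\sigma/(k-v).
\end{equation}

Since $e=d^{O(1)}$ and $v\geq d^{r\delta}$, there is an integer $i=O(1)$ with $\binom{v+i-1}{i}>\dim S_{ie}$. Among the forms of degree $i$ over $E_\sigma$, those that vanish on all the earlier $g_{\sigma'}$ have codimension at most $\dim S_{ie}$. Suppose that the value $g_\sigma(p)$ at a point $p\in\CC^r$ has transcendence degree at least $v$ over $E_\sigma$. Then the monomials of degree $i$ in its coordinates span a space of dimension at least $\binom{v+i-1}{i}$. So there is a form $G_\sigma$ of degree $i$ that vanishes on all the earlier $g_{\sigma'}$ and not at $g_\sigma(p)$.

We choose forms $G_\sigma$ vanishing on the earlier blocks as described below. By triangularity, the rank of \eqref{blockmap} is at least $\sum_\sigma(|D\cap m\sigma|-\ell_\sigma)$, where $\ell_\sigma$ is the codimension of the image of $G_\sigma(g_\sigma)U_\sigma^{m-i}$ in $\CC^{D\cap m\sigma}$. There are three cases.

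Suppose first that $c_\sigma<k/2$. Then $U_\sigma=S^\square_b$ by \eqref{span}, and $g_\sigma(0)$ has transcendence degree greater than $k/2\geq v$. So we can choose $G_\sigma$ with $G_\sigma(g_\sigma)$ having nonzero constant term. Since $D$ is a staircase, $\CC^{D\cap m\sigma}$ is a quotient ring of the polynomial ring, and $G_\sigma(g_\sigma)$ is a unit in it. Hence $\ell_\sigma$ is the number of points of $D\cap m\sigma$ outside the corner cube of side $(m-i)b$.

Suppose next that $k/2\leq c_\sigma\leq v(k-v)$. The tuple $g_\sigma$ has transcendence degree at least $v^2$, and it is determined by its values at $v$ suitable points. One of these values has transcendence degree at least $v$, so we can arrange that $G_\sigma(g_\sigma)\neq0$. By Lemma~\ref{prod},
\[
\ell_\sigma\leq\dim S^\square_{mb}-\dim S^\square_{(m-i)b}+d^r\codim U_\sigma
\leq O(d^{r-1}v)+\frac{d^rc_\sigma}{k-v}.
\]
As $v/d=O(d^{-\delta})$ and $c_\sigma\geq k/2$, this is at most $(1+O(d^{-\delta}))d^rc_\sigma/k$.

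Finally, if $c_\sigma>v(k-v)$, take $G_\sigma=0$. Then $\ell_\sigma\leq d^rv\leq d^rc_\sigma/(k-v)$.

By Lemma~\ref{cover} with $\theta=i/m$, the losses in the first case, together with the points of $D$ outside all the cubes $m\sigma$, amount to $O(d^{-\delta})|D|$. The losses in the other two cases amount to at most $(1+O(d^{-\delta}))d^rc/k$.
\end{proof}

Let $\mc Z\subset A$ be an irreducible, closed, $GL_N$-invariant subset of codimension $c$, with generic point $f$. Write $\dim V-c_i$ for the transcendence degree of the entry $f_i$ over $f_1,\dots,f_{i-1}$. Invariance under permutations gives
\begin{equation}\label{mono}
c_1\leq c_2\leq\dots\leq c_N,\qquad\sum c_i=c.
\end{equation}

\begin{prop}\label{powers}
There are numbers $k'\leq\iota/4$ and $0\leq\varepsilon\leq\min(1,\iota/4d^r)$, with $k'$ an integer, such that the following holds. For $\mc Z$ as above and general $f\in\mc Z$, the span $U'$ of $f_1,\dots,f_{k'}$ satisfies
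\[
\codim (U')^m\leq(1+\varepsilon)\,d^r\Big\lfloor\frac{c}{N-k'}\Big\rfloor\qquad(m=d-1,\ d).
\]
\end{prop}

\begin{proof}
Put $s_0=\lfloor c/(N-k')\rfloor$. Suppose first that $d<L_0$ or $e<d^{2\delta}$. Then $\dim V\leq\iota/4$, because $C$ is large and $2r\delta\leq r-\delta$. Take $k'=\dim V$ and $\varepsilon=0$. By invariance $U'=U_f$, and as in \eqref{span} its codimension is at most $s_0$. Now apply Lemma~\ref{prod}.

Otherwise take $k$ as in Lemma~\ref{batch}, and let $k'=j_0k$ with $j_0=O(1)$ chosen below. Let $w_j$ be the codimension of the $m$th power of the span of $f_1,\dots,f_{jk}$. When $f_1,\dots,f_{(j-1)k}$ are fixed and general, the next $k$ entries range over a cone. By \eqref{mono} its components have codimension at most $ks_0$, for $j\leq j_0$. Lemma~\ref{batch} gives
\[
w_j\leq O(d^{-\delta})w_{j-1}+(1+O(d^{-\delta}))d^rs_0 .
\]
Since $w_0=d^{O(1)}$, we can choose $j_0=O(1)$ so that $w_{j_0}\leq d^{-1}+(1+O(d^{-\delta}))d^rs_0$. If $s_0=0$, the integer $w_{j_0}$ is zero. If $s_0\geq1$, the first term is absorbed by the second. Thus $k'=O(d^{1-\delta})$ and $\varepsilon=O(d^{-\delta})$ will do.
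\end{proof}

Now let $F$ vary in the space $\mc F$ of forms of degree $d$ in $N$ variables. The group $GL_N$ acts on $\mc Q=\{(F,f):F(f)=0\}$.

\begin{lem}\label{incid}
Let $\mc I\subset\mc Q$ be irreducible, closed and invariant, and suppose that it dominates $\mc F$. Let $\dim B+\kappa$ be the codimension in $A$ of its general fiber over $\mc F$. Let $c$ be the codimension of the closure $\mc Z$ of its image in $A$. Let $c'$ be the codimension of its fiber over a general $f\in\mc Z$ in the vector space $\{G\in\mc F:G(f)=0\}$. Then
\[
\kappa\geq c'+\frac{\iota}{2N}\,c .
\]
If $U_f^d\neq B$ for general $f\in\mc Z$, then $c\geq N/2$.
\end{lem}

\begin{proof}
Computing $\dim\mc I$ in two ways gives $\kappa=c+c'-\codim U_f^d$. In Proposition~\ref{powers} we have $(1+\varepsilon)d^r\leq d^r+\iota/4$ and $N-k'\geq d^r+3\iota/4$. Hence $\codim U_f^d\leq(1-\iota/2N)c$. If $c<N/2$, then $c<N-k'$, and the same proposition gives $U_f^d=B$.
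\end{proof}

For $P=\square$ and $e=e_1$, define upper semicontinuous functions
\[
h(F,f)=\codim\sum_i\partial_iF(f)\,S_{e-e/L},\qquad s(f)=\codim U_fS_e .
\]
The first counts obstructions after a negative twist. The second measures base points. The result of this section is the following.

\begin{prop}\label{low}
For general $F$ the following hold.
\begin{enumerate}
\item For $P=\Delta$, the conclusions of Theorem~\ref{cone} hold for all low $e$.
\item Let $P=\square$ and $e=e_1$. Let $Z\subset Q_e$ be an irreducible closed subset on which $h(F,f)\geq h$ and $s(f)\geq s$. Then
\[
\codim_AZ\geq\dim B+\gamma h+\lambda s .
\]
\end{enumerate}
\end{prop}

\begin{proof}
We use finitely many closed invariant subsets of $\mc Q$. Their components are invariant. For general $F$, only the components that dominate $\mc F$ meet the fiber over $F$, and they meet it in the generic dimension. So we may apply Lemma~\ref{incid} to these components.

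(1) Where $U_f^d=B$, the map $(F,f)\mapsto F(f)$ is a submersion. By generic smoothness, if $F$ is general then $d\Phi$ is surjective at every $f\in Q_e$ with $U_f^d=B$. A dominating component of the locus $U_f^d\neq B$ has $c\geq N/2$, and so $\kappa\geq\iota/4\geq4$.

A general element of $A$ is an embedding, since $N\geq2r+2$. So a dominating component of the locus of non-embeddings has $c>0$, and hence $\kappa>0$. Every component of $Q_e$ has codimension at most $\dim B$, so it contains embeddings.

(2) Let $\mc I$ be a dominating component of the locus where $h(F,f)\geq h$ and $s(f)\geq s$. Apply Lemma~\ref{gens} to the first $n_0$ entries of $f$. By \eqref{mono},
\[
s\leq c_1+\dots+c_{n_0}\leq\frac{n_0c}{N}\leq\frac{2n_0\kappa}{\iota}\leq\frac{\kappa}{2\lambda}.
\]

Now fix a general $f\in\mc Z$, and consider the linear map
\[
\{G\in\mc F:G(f)=0\}\rightarrow S_{(d-1)e}^{\,N-k'},\qquad G\mapsto(\partial_iG(f))_{i>k'} .
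\]
Take $G=G_0+\sum_{i>k'}x_iG_i$, where $G_0$ and the $G_i$ involve only the first $k'$ variables. This shows that the image contains every tuple $(g_i)$ with $g_i\in(U')^{d-1}$ and $\sum f_ig_i\in(U')^d$. By Proposition~\ref{powers}, the image has codimension at most
\[
(N-k'+1)\cdot\frac{2d^rc}{N-k'}\leq4d^rc .
\]
The image of a component of the fiber $\mc I_f$ therefore has codimension at most $4d^rc+c'$. Since $N-k'\geq(d+1)^r+2^r$, Lemma~\ref{gens} applies with $m=(d-1)e$ and $m'=e-e/L$. Using $\iota/N\geq d^{-\delta}/2$, we obtain
\[
h\leq4d^rc+c'\leq16d^{r+\delta}\kappa\leq\frac{\kappa}{2\gamma}.
\]
The two bounds together give $\kappa\geq\gamma h+\lambda s$.
\end{proof}

\section{Dimension Results in High Degree}\label{sec-dim}

From now on $F$ is a fixed nonsingular form satisfying Proposition~\ref{low}. These are finitely many generality conditions. We take $P=\Delta$, so that $S=\CC[t_0,\dots,t_r]$, and we assume $e>e_1^2$. For $f\in A$ define homogeneous ideals
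\[
I_f=(\partial_1F(f),\dots,\partial_NF(f)),\qquad\mf u_f=(f_1,\dots,f_N).
\]
The image of $d\Phi_f$ is $(I_f)_{de}$. Put $m_0=de-\lceil e/L\rceil$.

\begin{prop}\label{robust}
Let $R=S/\mf k$ be a graded quotient of $S$, and suppose that $R_{de}$, $R_{m_0}$ and $R_{2e}$ have dimension at most $w$. Let $Z\subset A$ be an irreducible closed cone such that every $f\in Z$ satisfies
\[
F(f)\in\mf k,\qquad\dim(R/I_fR)_{m_0}\geq h,\qquad\dim(R/\mf u_fR)_{2e}\geq s .
\]
Then
\[
\codim_AZ\geq\dim R_{de}+\gamma h+\lambda s-O(\lambda Lw/e_1).
\]
\end{prop}

\begin{proof}
Take blocks with $b=e_1$ and $q=e_1+L$. Apply Lemma~\ref{spec} to the following three triples $(\mc G,\nu,K)$:
\[
(\CC F,\ 0,\ \mf k_{de}),\qquad(\langle\partial_iF\rangle,\ 1-1/L,\ \mf k_{m_0}),\qquad(\langle x_i\rangle,\ 1,\ \mf k_{2e}).
\]
We obtain a cone $Z_0$ and staircases $D$, $D'$, $D''$. By Lemma~\ref{cover}, the blocks at the relevant level cover all but $O(Lw/e_1)$ points of each staircase.

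Let $f$ be a general point of $Z_0$. The first triple shows that the coefficients of $F(f_\sigma)$ indexed by $D\cap d\sigma$ vanish. For the other two triples, the image of the map in Lemma~\ref{spec} is the direct sum of its images on the separate blocks, because $u\mapsto(u_\sigma)_\sigma$ is surjective. Hence
\[
\sum_\sigma h(F,f_\sigma)\geq h-O(Lw/e_1),\qquad\sum_\sigma s(f_\sigma)\geq s-O(Lw/e_1).
\]

Let $Z_\sigma\subset(S^\square_b)^N$ be the closure of the projection of $Z_0$. It is a cone. Impose on it the vanishing of the remaining $\dim S^\square_{db}-|D\cap d\sigma|$ coefficients of $F(f_\sigma)$. The result is nonempty, and its codimension has increased by at most that number. The functions $h(F,\cdot)$ and $s(\cdot)$ are, on this subset, at least their general values on $Z_\sigma$. Proposition~\ref{low}(2) therefore gives
\[
\codim Z_\sigma\geq|D\cap d\sigma|+\gamma h(F,f_\sigma)+\lambda s(f_\sigma).
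\]
Sum over $\sigma$, and use $\codim Z=\codim Z_0\geq\sum_\sigma\codim Z_\sigma$.
\end{proof}

\section{Localizing Obstructions}\label{sec-loc}

We need the following case of Skoda's division theorem; see \cite{EL} and \cite[Theorem 9.6.31]{Laz}.

\begin{thm}\label{skoda}
Let $J\subset S$ be generated by forms $g_1,\dots,g_l$ of degree $k$. Let $g$ be a form of degree at least $(r+1)k$ such that, locally on $\PP^r$, $|g|$ is bounded by a constant times $\max_i|g_i|^{r+1}$. Then $g\in J$.
\end{thm}

Indeed, such a $g$ is a section of the multiplier ideal of $J^{r+1}$, to which the cited theorem applies. Define integers
\begin{gather*}
m_1=de-\lceil e/2L\rceil,\qquad j=\lfloor e/L^{3r+2}\rfloor,\qquad k_1=\lfloor e/L^{3r+5}\rfloor,\\
M'=(r+1)(d-1),\qquad M=\lceil M'e/j\rceil .
\end{gather*}
Then $M=O(L^{3r+3})$, and so
\begin{equation}\label{small}
(M+M')k_1=O(e/L^2).
\end{equation}
Let $\hat I_f$ be the largest homogeneous ideal that agrees with $I_f$ in degree $m_1$. A form $g$ of degree at most $m_1$ lies in $\hat I_f$ exactly when $gS_{m_1-\deg g}\subset I_f$. Put
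\[
\hat h(f)=\dim(S/\hat I_f)_{m_0},\qquad\mf b_f=(\mf u_f^{\sat})_{k_1},\qquad\hat s(f)=\codim\mf b_f .
\]
The functions $\hat h$ and $\hat s$ are constructible, and they are unchanged when $f$ is scaled.

Holding $\hat I_f$ fixed as $f$ varies would cost too many dimensions. The next lemma shows that it contains a product of powers of linear systems that are much cheaper to hold fixed.

\begin{lem}\label{root}
For every $f\in A$ there is a subspace $\mf a\subset S_{k_1}$ of codimension $O(\gamma\hat h(f)/L)$ such that $\mf a^M\mf b_f^{M'}\subset\hat I_f$.
\end{lem}

\begin{proof}
We omit $f$ from the notation. Put $k_0=\lfloor e/4(r+1)\rfloor$. By Lemma~\ref{gens} with $c=0$, there are $O(L^{2r})$ forms $G_i$ of degree $m_0-k_0$ with $\sum G_iS_{m_1-m_0}=S_{m_1-k_0}$. A form $g\in S_{k_0}$ lies in $\hat I$ exactly when all the $gG_i$ lie in $\hat I_{m_0}$. Hence $\codim\hat I_{k_0}=O(L^{2r})\hat h$.

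Let $J$ be the ideal generated by $\hat I_{k_0}$. Put $J'=(J^{r+1})^{\sat}$ and $R'=S/J'$. By Theorem~\ref{skoda},
\begin{equation}\label{inside}
J'_{m_1}\subset J_{m_1}\subset I_{m_1}.
\end{equation}
Choose a linear form $\ell$ that is a nonzerodivisor on $R'$. The Hilbert function of $R'$ is nondecreasing, so Lemma~\ref{prod} gives
\[
\dim R'_{2k_0}\leq\dim R'_{(r+1)k_0}=O(L^{2r})\hat h .
\]
We have $\dim(R'/\ell^jR')_x=\dim R'_x-\dim R'_{x-j}$. Summing over $x=k_0+j,\ k_0+2j,\dots$ up to $2k_0$, we find $x\in[k_0,2k_0]$ with
\[
\dim(R'/\ell^jR')_x=O(L^{2r}j/k_0)\,\hat h=O(\gamma\hat h/L).
\]
Define
\[
\mf a=\{a\in S_{k_1}: a\,t_i^{x-k_1}\in J'+(\ell^j)\text{ for }i=0,\dots,r\}.
\]
This has the required codimension. Every form of degree at least $e/2\geq(r+1)x$ lies in the ideal generated by the $t_i^{x-k_1}$. Therefore
\begin{equation}\label{lower}
az\in J'+(\ell^j)\qquad\text{for }a\in\mf a\text{ and }\deg z\geq e/2 .
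\end{equation}

Let $g\in\mf b^{M'}$. Locally on $\PP^r$, elements of $\mf b$ are bounded by a constant times $\max|f_i|$. Since $F$ is nonsingular, $\max|f_i|^{d-1}$ is bounded by a constant times $\max|\partial_iF(f)|$. As $jM\geq(r+1)(d-1)e$, Theorem~\ref{skoda} applies to $\ell^{jM}g$ and the ideal $I$. So we can write
\[
\ell^{jM}g=\sum_i\partial_iF(f)\psi_i .
\]

Let $a$ be a product of $M$ elements of $\mf a$, and let $y$ be a form with $\deg(agy)=m_1$. Apply \eqref{lower} $M$ times to get
\[
a\psi_iy\equiv\ell^{jM}z_i\pmod{J'}.
\]
Each application lowers the degree of the cofactor by $j-k_1\geq0$. The last cofactor $z_i$ has degree $m_1-(d-1)e\geq e/2$, so every application is legitimate. It follows that
\[
\ell^{jM}\Big(agy-\sum_i\partial_iF(f)z_i\Big)\in J'.
\]
Cancel $\ell^{jM}$ and use \eqref{inside}. This gives $agy\in I$, so $ag\in\hat I$.
\end{proof}

\begin{prop}\label{obstr}
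The closed cone $\Sigma=\{f\in Q_e:(I_f)_{m_1}\neq S_{m_1}\}$ has codimension at least $\dim B+4$ in $A$.
\end{prop}

\begin{proof}
Let $Z$ be a component of $\Sigma$, of codimension $\dim B+\kappa$. Replace it by a dense open subcone on which $\hat h$ and $\hat s$ take constant values $h$ and $s$. We have
\begin{equation}\label{either}
s\geq1\qquad\text{or}\qquad\gamma h\geq8 .
\end{equation}
Otherwise $\mf a=\mf b_f=S_{k_1}$ in Lemma~\ref{root}, which forces $(I_f)_{m_1}=S_{m_1}$.

\medskip
\emph{Fixing a subscheme.} For tuples $g,g'\in S_{k_1}^{\,n_0}$, let $(g)$ and $(g')$ be the ideals they generate, and put $J_1=(g)^M(g')^{M'}$. Let $f\in Z$, and take $g$ and $g'$ to be general tuples of elements of $\mf a$ and $\mf b_f$. Then
\begin{equation}\label{cond1}
J_1\subset\hat I_f\cap\mf u_f^{\sat}.
\end{equation}
By Lemma~\ref{gens}, the spaces $(g)_{2k_1}$ and $(g')_{2k_1}$ have codimension at most $n_0\codim\mf a$ and $n_0s$. Let $l\in\{de,m_0,2e\}$. By \eqref{small} we have $4(M+M')k_1<l$, and also $\lceil l/2k_1\rceil\leq L^{3r+6}$. Apply Lemma~\ref{prod} to the subspace $(g)_{2k_1}^{2M}(g')_{2k_1}^{2M'}S_{l-4(M+M')k_1}$ of $J_1^2$. It gives
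\begin{equation}\label{cond2}
\dim(S/J_1^2)_l\leq w:=O(L^{3r^2+6r})(h+s).
\end{equation}

Conditions \eqref{cond1} and \eqref{cond2} are constructible in $(f,g,g')$. For each $f\in Z$ they hold on a set of pairs $(g,g')$ of codimension at most
\[
\mu:=O(\gamma h/L)+n_0s .
\]
Counting dimensions, there is a single pair $(g,g')$ for which they hold on an irreducible locally closed cone $Z^\circ\subset Z$ with $\dim Z^\circ\geq\dim Z-\mu$. Fix this pair. Put $R=S/J_1^2$ and $A_1=(J_1)_e^{\oplus N}\subset A$. After shrinking $Z^\circ$, the restriction of $d\Phi_f$ to $A_1$ has constant rank $\rho$ for $f\in Z^\circ$.

\medskip
\emph{Discarding the other equations.} The ideal $J_1$ is generated in degree $k_2=(M+M')k_1$, and $de-k_2\geq m_1$ by \eqref{small}. So for $f\in Z^\circ$, condition \eqref{cond1} gives $(J_1)_{de-k_2}\subset I_f$. Therefore
\begin{equation}\label{square}
(J_1^2)_{de}=(J_1)_{k_2}(J_1)_{de-k_2}\subset\sum_i\partial_iF(f)\,(J_1)_e=d\Phi_f(A_1).
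\end{equation}
Let $Z'$ be the closure of the irreducible cone
\[
\{f+u: f\in Z^\circ,\ u\in A_1,\ d\Phi_f(u)\in J_1^2\}.
\]
The fiber of $Z^\circ\rightarrow A/A_1$ through $f$ has tangent space inside the kernel of $d\Phi_f|_{A_1}$. So the image of $Z^\circ$ has dimension at least $\dim Z^\circ-(\dim A_1-\rho)$. By \eqref{square}, the fiber of $Z'$ over each point of this image contains an affine space of dimension $\dim A_1-\rho+\dim(J_1^2)_{de}$. Hence $\dim Z'\geq\dim Z^\circ+\dim B-\dim R_{de}$, which gives
\begin{equation}\label{upper}
\codim_AZ'\leq\dim R_{de}+\kappa+\mu .
\end{equation}

\medskip
\emph{Applying the estimate.} Let $f'=f+u$ with $f$ and $u$ as above. Then
\[
F(f')\equiv F(f)+d\Phi_f(u)\equiv0\pmod{J_1^2}.
\]
Since $f'\equiv f$ modulo $J_1$, condition \eqref{cond1} gives $I_{f'}+J_1^2\subset\hat I_f$ and $\mf u_{f'}+J_1^2\subset\mf u_f^{\sat}$. The Hilbert function of $S/\mf u_f^{\sat}$ is nondecreasing. Therefore
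\[
\dim(R/I_{f'}R)_{m_0}\geq h,\qquad\dim(R/\mf u_{f'}R)_{2e}\geq s .
\]
These conditions are closed, so Proposition~\ref{robust} applies to $Z'$. By \eqref{cond2} and the choice of $e_1$, its error term is
\[
O(\lambda Lw/e_1)=O(\gamma L^{-1/2})(h+s).
\]
Comparing with \eqref{upper}, and taking $L_0$ large, we find
\[
\kappa\geq\gamma h+\lambda s-\mu-O(\gamma L^{-1/2})(h+s)\geq\tfrac12\gamma h+4s .
\]
By \eqref{either}, $\kappa\geq4$.
\end{proof}

\section{Irreducibility}

\begin{proof}[Proof of Theorem~\ref{cone}]
Low degrees are covered by Proposition~\ref{low}(1), so let $e>e_1^2$. If $f\in Q_e\setminus\Sigma$, then $I_f$ contains every form of degree at least $m_1$, and $d\Phi_f$ is surjective. Thus (1) follows from Proposition~\ref{obstr}.

For (2), note that $Q_e\setminus\Sigma$ is smooth. It is nonempty because every component of $Q_e$ has codimension at most $\dim B$. Its points $f$ have no base points, since $I_f$ has no zeros.

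Let $\xi\subset\PP^r$ be a subscheme of length two. Its ideal $I_\xi$ is generated in degrees at most $2$, and $m_1\leq de-2$. Hence $d\Phi_f$ maps $(I_\xi)_e^{\oplus N}$ onto $(I_\xi)_{de}$. It follows that restriction to $\xi$ is a submersion from $Q_e\setminus\Sigma$ to the variety of nowhere vanishing solutions of $F=0$ in $H^0(\OO_\xi(e))^N$. This variety is smooth of dimension $2(N-1)$. The solutions that fail to embed $\xi$ form a subset of dimension $N$, and so of codimension $N-2>2r$. The subschemes $\xi$ form a family of dimension $2r$. So a general point of $Q_e\setminus\Sigma$ embeds every $\xi$, and is a closed embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The scheme $Q_e$ is cut out in $A$ by $\dim B$ equations. By Theorem~\ref{cone}(1), $d\Phi$ is surjective at a general point of each component. So $Q_e$ is a complete intersection of dimension $\dim A-\dim B$, and its singular locus has codimension at least $4$. It is normal by Serre's criterion. Being a closed cone, it is connected, and hence integral.

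By Theorem~\ref{cone}(2), the closed embeddings form a nonempty open subscheme of the projectivization of $Q_e$. This open subscheme is a $PGL_{r+1}$-torsor over $R^r_e(X)$. Therefore $R^r_e(X)$ is an integral local complete intersection, regular in codimension $3$, of dimension
\[
\dim A-\dim B-(r+1)^2 ,
\]
which is \eqref{expdim}. A local complete intersection that is regular in codimension $3$ is locally factorial, by Grothendieck's theorem \cite[XI, Corollaire 3.14]{SGA2}.
\end{proof}

\end{document}
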